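\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\Hb{\mathbb{H}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Eb{\mathbb{E}}
\newcommand\n{\mathfrak{n}}
\newcommand\p{\mathfrak{p}}
\newcommand\Z{\mathbf{Z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\centerline{\large\bf Critical Liouville quantum gravity encoded by a planar Brownian excursion}

\bigskip

{\leftskip=2truecm \rightskip=2truecm \small
\noindent{\slshape\bfseries Summary.}

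\noindent We show that a Brownian excursion in the upper half-plane carries exactly the same information as a critical Liouville quantum gravity disk decorated by an independent Gaussian free field. Each is a measurable function of the other, with no additional randomness. The growth-fragmentation of A\"id\'ekon and Da Silva gives the boundary lengths, and the time of the excursion parametrizes a continuous space-filling curve by quantum area. This is a mating of trees theorem at $\gamma=2$, and it answers a question of Aru, Holden, Powell and Sun.\par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $u=(x,y)$ be a Brownian excursion in the upper half-plane $\Hb$ from $0$ to $z>0$. We write $\gamma_z$ for its law and $T(u)$ for its duration. A \emph{sub-excursion} is an excursion of $u$ above some horizontal line, and its \emph{size} is its horizontal displacement. As the line is raised, sub-excursions split in two at the local minima of $y$. A\"id\'ekon and Da Silva \cite{ADS} proved that the sizes evolve as a signed self-similar growth-fragmentation. At a splitting, the sizes of the two siblings add up to the size of the parent, so at most one of them has the opposite sign to the parent. We call such a sub-excursion \emph{reversed}.

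On the other side, let $(\D,\phi,1)$ be a critical ($\gamma=2$) Liouville quantum gravity (LQG) disk with boundary length $z$, rooted at the boundary point $1$. Let $\mu$ be its area measure, normalized as in Section \ref{s:disks}. Let $h$ be an independent Gaussian free field (GFF) with zero boundary conditions. The field $h$ is equivalent to a nested conformal loop ensemble $\CLE_4$ together with a jump $\pm2\lambda$ across each loop. We denote by $\mathcal S$ the quadruple $(\D,\phi,h,1)$, seen up to conformal maps. Our main result is the following.

\begin{Thm}\label{thm:main}
There is a measurable function $u$ of $\mathcal S$, constructed in Sections \ref{s:cells} and \ref{s:brownian}, with the following properties.
\begin{enumerate}
\item[(i)] The path $u$ is a Brownian excursion with law $\gamma_z$.
\item[(ii)] Almost surely, $\mathcal S$ is a measurable function of $u$.
\item[(iii)] There is a continuous curve $\p$ from $[0,T(u)]$ onto $\overline\D$ which sends Lebesgue measure to $\mu$ and takes the same value at the two ends of each sub-excursion. The loops of the nested $\CLE_4$ are in bijection with the reversed sub-excursions, and $\p$ maps the time interval of such a sub-excursion $e$ onto the closed region enclosed by its loop. The quantum length of the loop is the absolute value of the size of $e$, and the enclosed quantum area is the duration of $e$. The jump of $h$ across the loop is $-2\lambda$ if $e$ precedes its sibling, and $2\lambda$ otherwise.
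\end{enumerate}
\end{Thm}

\noindent{\bf Remarks.}
\begin{itemize}
\item The curve $\p$ factors through the Brownian continuum random tree coded by $y$, whose branches are mapped to level lines of $h$. The coordinate $x$ tells how the $\CLE_4$ loops are glued along this tree. The curve can be seen as a continuous space-filling $\SLE_4$.
\item The growth-fragmentation of \cite{ADS} forgets which of two siblings comes first. Restoring this one bit per splitting gives back the whole surface, with its conformal structure and its free field.
\item The proof contains an estimate of independent interest (Proposition \ref{p:square}). In any simply connected domain, the squared diameters of the components of the two-valued set $\mathbb A_{-\lambda,\lambda}$ have expected sum at most a universal constant times the area.
\end{itemize}

\noindent{\bf Related works.} For $\gamma<2$, Duplantier, Miller and Sheffield \cite{DMS} proved that an LQG surface decorated by a space-filling SLE and a correlated planar Brownian motion determine each other. Aru, Holden, Powell and Sun \cite{AHPS} took the limit $\gamma\uparrow2$. They obtained a coupling of a half-plane excursion with a critical disk and the \emph{uniform} exploration of a $\CLE_4$. There, the exploration is not a continuous curve, independent coin tosses are needed to define the excursion, and the excursion does not determine the surface. They asked whether there is another mating of trees at $\kappa=4$ with measurability in both directions \cite[Section 1.1]{AHPS}. Theorem \ref{thm:main} provides one.

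We use instead Sheffield's symmetric $\SLE_4(-2)$ exploration \cite{She}, which is a function of $h$ \cite{MSW17}. The law of the boundary lengths along one of its branches is due to Kammerer \cite{Kam}, following the subcritical work \cite{MSW22}, and we take it as an input. Kammerer, and Ang and Gwynne \cite{AG23} for the loops, also show that the regions cut out are independent unrooted quantum disks. We need the stronger statement for rooted disks, since the roots record how the regions are glued. We prove it by letting $\gamma\uparrow2$, a method used in \cite{HP,AHPS,AG23,Kam}. The idea of obtaining measurability from the Efron--Stein inequality comes from \cite{DMS}. Running it at $\kappa=4$ requires the removability of $\SLE_4$ \cite{KMS} and a new control on the Euclidean size of the regions. For the latter we use chains of Whitney squares, in the spirit of \cite{JS}.

\medskip

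\noindent{\bf Connection with random planar maps.} In \cite{ADS}, the growth-fragmentation is interpreted as the peeling of a planar map decorated by the $O(2)$ loop model. Our exploration is the continuum version of peeling always at the same place, while recording on which side each event occurs. Theorem \ref{thm:main} shows that nothing is lost by this record in the continuum, as is the case for the contour functions of tree-decorated maps when $\gamma<2$.

\medskip

The paper is organized as follows. Section \ref{s:prelim} collects the known results that we use and describes one step of the exploration. The branching property is proved in Section \ref{s:markov}. In Section \ref{s:cells}, we iterate the exploration and bound the size of the cells. The excursion is constructed in Section \ref{s:brownian}, and the surface is reconstructed from it in Section \ref{s:reconstruction}.

\section{Exploring a critical quantum disk}\label{s:prelim}

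\subsection{Level lines of the free field}

We normalize $h$ so that its covariance is $-\log|w-w'|+O(1)$, and set $\lambda=\pi/2$. A level line of height $c$ has boundary values $c-\lambda$ and $c+\lambda$ on its two sides. We refer to \cite{WW,ASW,AS} for the facts below when no other source is given.

A \emph{pocket} is a Jordan domain whose boundary is divided by two \emph{tips} into an inner side, where the field has some boundary value $c$, and an outer side, where it has boundary value $c\pm\lambda$. To \emph{split} the pocket is to draw the level line of height $c$ from tip to tip. This is a simple $\SLE_4(0;-1)$ curve, which avoids the outer side and bounces on the inner side. It leaves one domain along the outer side, with constant boundary value $c\pm\lambda$. It also leaves smaller pockets along the inner side, with outer value $c\mp\lambda$.

Let $h$ have zero boundary values in a Jordan domain $D$. The zero level line between two boundary points is a simple $\SLE_4(-1;-1)$. Its complementary components are pockets with inner side on $\partial D$. Split them, then split the new pockets, and so on. The closure of the union of $\partial D$ and all these curves is the two-valued set $A=\mathbb A_{-\lambda,\lambda}$, which does not depend on the two points. We call \emph{components of $A$} the components of $D\setminus A$.

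\begin{itemize}
\item[(L1)] The set $A\cap D$ has zero Lebesgue measure and is a union of disjoint simple arcs. Each arc separates a component with value $\lambda$ from one with value $-\lambda$. Components are Jordan domains which touch $\partial D$. Only finitely many arcs, pockets and components have diameter larger than any $\eps>0$. The zero level line between two boundary points lies in $A$ and contains every arc which separates them.
\item[(L2)] Let $A_0=\partial D$, and obtain $A_{k+1}$ from $A_k$ by drawing $A$ in each component. Given $A_k$, the field consists of independent GFFs with constant boundary values, and $\Eb[h\,|\,A_k]\to h$. Stopping in each component when the value reaches $\pm2\lambda$ gives the $\CLE_4$, whose loops are disjoint and avoid $\partial D$. Restarting inside the loops gives the nested $\CLE_4$. The component of $A_k$ containing a fixed point a.s.\ shrinks to this point.
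\item[(L3)] Suppose that the boundary values are piecewise constant in $\{0,\lambda\}$. Then the components with value $-\lambda$ avoid the first passage set of level $-\lambda$. By \cite{ALS}, in a suitable coupling this set contains a Poisson process of boundary-to-boundary Brownian excursions, with intensity a fixed multiple of the excursion measure.
\item[(L4)] Almost surely, for every arc $\alpha$ of $A$ and every open set $U\subset D$, a continuous injective map on $U$ which is conformal on $U\setminus\alpha$ is conformal on $U$.
\end{itemize}

Property (L4) is the removability theorem of \cite{KMS}. Indeed, away from $\partial D$ the arcs are absolutely continuous with respect to $\SLE_4$. The statement is local because, given its beginning and its end, a short middle piece of an $\SLE_4$ which stays in a small subdomain is absolutely continuous with respect to $\SLE_4$ in that subdomain. Countably many subdomains suffice.

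\subsection{Quantum disks}\label{s:disks}

A critical quantum surface is a pair $(D,\phi)$ modulo the changes of coordinates $\phi\mapsto\phi\circ f+2\log|f'|$. The field $h$ transforms by composition. We write $\mu$ and $\nu$ for the area and length measures. They have full support and no atoms, and $\mu$ does not charge independent sets of zero Lebesgue measure. The lengths of an independent $\SLE_4$-type curve measured from its two sides agree \cite{HP}.

The critical disk is defined in a horizontal strip \cite{AHPS,AG23}. Its field is the lateral part of a free-boundary GFF, plus a two-sided Brownian motion conditioned to stay negative, plus the constant which gives the boundary the prescribed length. The two ends of the strip are independent samples from $\nu$. Keeping one of them gives a \emph{rooted disk}. Multiplying lengths by $\ell$ multiplies areas by $\ell^2$. A \emph{unit disk} has boundary length $1$.

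We also use the subcritical disks with LQG parameter $\sqrt\kappa$, for $\kappa\in[7/2,4)$. Their area and length measures are divided by $4-2\sqrt\kappa$.

\begin{itemize}
\item[(Q1)] In suitable embeddings in $\D$, the field, area measure and length measure of the rooted unit disk converge jointly in law to the critical ones as $\kappa\uparrow4$ \cite[Lemma 4.5]{AHPS}.
\item[(Q2)] For $\kappa<4$, the area $\widehat A$ of a unit disk has an inverse gamma law with shape $4/\kappa$ \cite[Theorem 1.2]{AG21}.
\item[(Q3)] Let $\kappa<4$ and $W_1,W_2>0$. An independent $\SLE_\kappa(W_1-2;W_2-2)$ cuts a two-pointed disk of weight $W_1+W_2$, with given side lengths, into disks of weights $W_1$ and $W_2$, which are independent given their side lengths \cite[Theorem 2.2]{AHS}. A disk of weight $W<\kappa/2$ is a chain of disks of weight $\kappa-W$, independent given their side lengths. A disk of weight $2$ with given side lengths is a rooted disk, with a second point at the prescribed distance from the root \cite{DMS}.
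\item[(Q4)] A log-correlated Gaussian field is a measurable function of its critical chaos \cite{Vih} (see \cite{BSS} for the subcritical case).
\end{itemize}

By (Q1) and (Q2), the area of a critical unit disk is a multiple of an inverse exponential variable. So is $T(u)$ under $\gamma_1$ \cite{ADS}. We fix the multiplicative constant in $\mu$ so that these two laws coincide.

\subsection{One step of the exploration}

Let $(D,\phi,o)$ be a rooted disk of length $z$, with an independent GFF $h$. Fix $v\in(0,z)$, and let the \emph{target} $o'$ be the boundary point at clockwise length $v$ from $o$. The \emph{trunk} $\eta$ is the zero level line from $o$ to $o'$, with value $-\lambda$ on its left.

This time we regard the components of $D\setminus\eta$ as pockets with inner side \emph{on the trunk}, and we split them repeatedly. Each pocket leaves a \emph{cell} along its outer side. The first pockets have depth $1$, the pockets that they produce have depth $2$, and so on.
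\begin{itemize}
\item Cells of odd depth have value $0$. We call them \emph{cut-outs}, and root them at the last point where $\eta$ touches them.
\item Cells of even depth have value $-2\lambda$ on the left of $\eta$ and $2\lambda$ on its right. We call them \emph{loops}, and root them at the first point where $\eta$ touches them.
\end{itemize}
In both cases the root is a tip of the pocket. By \cite{MSW17} (see also \cite[Section 1]{Leh}), the loops are the $\CLE_4$ loops which touch $\eta$, and tracing them along $\eta$ gives the symmetric $\SLE_4(-2)$. Only finitely many cells have diameter larger than $\eps$, and the boundary of a cell contains no arc of $\eta$. The exploration is \emph{target invariant}. That is, the exploration towards another boundary point agrees with this one until that point is cut off, and then continues in the cut-out from its root.

Remove from $D$ the trunk up to time $a$ and the loops that it has touched. Let $D_a$ be the remaining component with $o'$ on its boundary. Let $L_a$ and $R_a$ be the lengths of the left and right arcs of $\partial D_a$ between $\eta(a)$ and $o'$.

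\begin{Thm}[Kammerer {\cite[Section 3]{Kam}}]\label{t:kam}
The trunk has an intrinsic parametrization $\eta:[0,\zeta]\to\overline D$ for which $(L,R)$ is c\`adl\`ag. The jumps of $L$ and $R$ correspond to the cells on the left and on the right. They occur when $\eta$ reaches the root of the cell, and are equal to the boundary length of the cell for a loop and to minus this length for a cut-out. For $a>0$ and measurable $H\ge0$,
\begin{equation}\label{eq:LR}
\Eb\big[H((L_b,R_b)_{b\le a});\,a<\zeta\big]=\Eb\Big[H((\widetilde L_b,\widetilde R_b)_{b\le a})\,\frac{z^2}{(\widetilde L_a+\widetilde R_a)^2};\ \widetilde L,\widetilde R>0\text{ on }[0,a]\Big],
\end{equation}
where $\widetilde L,\widetilde R$ are independent symmetric Cauchy processes with L\'evy measure $\mathrm dr/(\pi r^2)$, started from $v$ and $z-v$.
\end{Thm}

Our time is $\pi/2$ times that of \cite{Kam}. The target there is a typical point, which gives \eqref{eq:LR} for almost every $v$. The other values follow from target invariance, by approaching $v$ along good values.

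The process $(L,R)$ describes how the pieces are glued. Call \emph{skeleton} the union of $\partial D$, the trunk and the boundaries of the cells.

\begin{Lem}\label{l:glue}
Consider two coupled copies of the exploration with the same process $(L,R)$. Almost surely there is a homeomorphism between their skeletons which preserves the parametrization of the trunk, and the parametrizations of $\partial D$ and of each cell boundary by clockwise length from the root.
\end{Lem}

\begin{proof}
We look at the left side. Label each point of the left arc of $\partial D_a$ by its distance to $o'$ along this arc. Since length is local, a point keeps its label as long as it stays on $\partial D_a$. The left arc of $\partial D$ is labelled by $[0,L_0]$. The boundary of a cell with jump time $b$ is labelled by the interval between $L_{b-}$ and $L_b$, whose two ends correspond to the root.

Let $q$ have label $r$ on $\partial D$ (set $b=0$), or be a point other than the root with label $r$ on a loop with jump time $b$. Let $a$ be the first time after $b$ at which $\min(L_{a-},L_a)\le r$. If $q=\eta(a)$, then $r$ equals $L_{a-}$ or $L_a$. If $q\neq\eta(a)$, a boundary arc around $q$ is left untouched just before time $a$, and is cut off at time $a$. Then $L_a<r<L_{a-}$, the point $q$ is not on $\eta$, and it is shared with exactly one other cell boundary, namely that of the cut-out at time $a$, where it has label $r$.

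Next, let $q$ be a point other than the root with label $r$ on a cut-out with jump time $a$. Either $q$ is one of the shared points just described, or $q=\eta(b)$, where $b$ is the last time before $a$ at which $\min(L_{b-},L_b)\le r$.

All identifications between the pieces of the skeleton are therefore read from $(L,R)$, and the maps prescribed on the pieces define a bijection. It is continuous, as is its inverse, because in both copies all cells touch the trunk and their diameters tend to $0$.
\end{proof}

\section{The branching property}\label{s:markov}

\begin{Prop}\label{p:branching}
Conditionally on $(L,R)$, the rooted cells are independent rooted critical disks, with boundary lengths given by the absolute values of the jumps. They carry independent GFFs with constant boundary values.
\end{Prop}

The last assertion is the Markov property of $h$. We obtain the first one from (Q3), and begin with two lemmas on SLE.

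\subsection{Continuity of the pockets in $\kappa$}

\begin{Lem}\label{l:avoid}
Let $\kappa\in[7/2,4]$ and $\rho,\rho'\in[-3/2,0]$. Consider an $\SLE_\kappa$ in $\Hb$ from $0$ to $\infty$, with a force point of weight $\rho$ at $1$ and a force point of weight $\rho'$ anywhere in $(-\infty,0^-]$. The probability that it comes within distance $\eps$ of $1$ is at most $C/\log(1/\eps)$, with $C$ universal.
\end{Lem}

\begin{proof}
Let $g_t$ be the Loewner maps and $W$ the driving function. Until $1$ is swallowed, set $V=g_t(1)$, $O=g_t(0^+)$ and
\[
X=V-W,\qquad J=\frac{V-O}{X}\in(0,1],\qquad \Upsilon=\frac{V-O}{g_t'(1)}.
\]
By Koebe's theorem, the distance from $1$ to the curve is at least $\Upsilon/4$. It no longer decreases once $1$ is swallowed. The force point of weight $\rho'\le0$ adds a nonnegative drift to $X$. Loewner's equation and It\^o's formula give
\[
\mathrm d\log\frac1\Upsilon=\frac{2J}{1-J}\frac{\mathrm dt}{X^2},\qquad
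\mathrm d\log J\le-\Big(4+\rho-\frac\kappa2+\frac{2J}{1-J}\Big)\frac{\mathrm dt}{X^2}+\sqrt\kappa\,\frac{\mathrm dB}{X}.
\]
We have $4+\rho-\kappa/2\ge1/2$. So the drift of $J^{1/8}$ is at most $-\frac18J^{1/8}\big(\frac14+\frac{2J}{1-J}\big)X^{-2}$. Treating $J\le1/2$ and $J\ge1/2$ separately, this is at most $-\frac1{128}\frac{2J}{1-J}X^{-2}$. Hence $J^{1/8}+\frac1{128}\log(1/\Upsilon)$ is a nonnegative local supermartingale started from $1$, and the result follows from Markov's inequality.
\end{proof}

\begin{Lem}\label{l:conv}
Let $\eta_n$ be $\SLE_{\kappa_n}(\rho_n;\rho'_n)$ curves in $\Hb$, with nonpositive weights and parameters tending to $(4,-1,-1)$ or $(4,0,-1)$. Let $\eta$ have the limiting parameters. Write $P_n(w)$ and $P(w)$ for the complementary components containing $w$. The curves can be coupled so that the following holds in probability, for fixed $w,w'$.
\begin{enumerate}
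\item[(a)] $P_n(w)$ is on the same side as $P(w)$ and converges to it in the Carath\'eodory sense. The tips converge in the uniformizing coordinates.
\item[(b)] If $P(w)$ and $P(w')$ are distinct and on the same side, then $P_n(w)$ and $P_n(w')$ are distinct and in the same order.
\end{enumerate}
\end{Lem}

\begin{proof}
The driving function and the force points converge jointly in law, locally uniformly \cite[Section 2]{Leh}. We couple them so that this holds almost surely. Suppose that $w$ is on the left of $\eta$, with swallowing time $t_w\le\infty$, and let $V$ be the left force point. Let $\Hb_t$ be the unbounded component at time $t$.

As $t\uparrow t_w$, the harmonic measure from $w$ in $\Hb_t$ of everything to the right of the tip tends to $0$. The harmonic measures of the two parts $(-\infty,V_t)$ and $(V_t,W_t)$ have positive limits. Therefore $r_t=|g_t(w)-V_t|/|W_t-V_t|\to0$. Given $\eps>0$, take $t<t_w$ with $r_t<\eps$. For large $n$, the same ratio for $\eta_n$ goes below $\eps$ at a stopping time $\tau\le t$.

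By Lemma \ref{l:avoid}, with probability $1-O(1/\log\frac1\eps)$ the future of $\eta_n$, mapped out at time $\tau$, avoids the half-disc centred at $V_\tau$ with radius $\sqrt\eps\,|W_\tau-V_\tau|$. In that case, a Brownian motion from $w$ leaves $P_n(w)$ and $\Hb_t^{n}$ at the same point of the base of this half-disc, except with probability $O(\sqrt\eps)$. So the two domains are close as seen from $w$, and so are the harmonic measures of the negative half-line in them. These harmonic functions determine the tips. Now $\Hb^n_t\to\Hb_t$ as $n\to\infty$, together with this harmonic measure, and $\Hb_t\to P(w)$ as $t\uparrow t_w$. This proves (a).

For (b), it is enough to show that finite swallowing times converge, since they determine the order and are distinct for distinct components on the same side. They are lower semicontinuous by the stability of Loewner's equation. Shortly before $t_w$, the gap $W-V$ is much smaller than the distance from $W$ to the other force point. While this remains so, $(W-V)/\sqrt{\kappa_n}$ is dominated by a Bessel process of dimension close to $3/2$. It thus hits $0$ in a short time with high probability, uniformly in $n$. The half-disc above, and with it $w$, is swallowed by then.
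\end{proof}

\subsection{Proof of Proposition \ref{p:branching}}

We use the following consequence of Chebyshev's inequality. If the variables $\xi_i\in[0,1]$ are independent given a $\sigma$-field $\mathcal G$, then
\begin{equation}\label{eq:tight}
\Pb\Big(\sum_i\Eb[\xi_i\,|\,\mathcal G]\ge K\Big)\le2\,\Pb\Big(\sum_i\xi_i\ge K/2\Big),\qquad K\ge8.
\end{equation}
By scaling we take $z=1$.

\emph{Step 1: the subcritical picture.} For $\kappa<4$, take a rooted unit disk with target at length $v$. It has weight $2$. Cut it by an $\SLE_\kappa(-1;-1)$. By (Q3), the pockets have weight $\kappa-1$. Split each of them by an $\SLE_\kappa(0;\kappa-5)$, which leaves a cell of weight $2$ and pockets of weight $3$. Split those by $\SLE_\kappa(0;-1)$ curves, which leave cells of weight $2$ and pockets of weight $\kappa-1$. Continue in this way, and root the cells at a tip according to the parity of their depth, as for $\kappa=4$.

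Rank the cells by decreasing boundary length $\ell_1\ge\ell_2\ge\cdots$. Let $\mathcal G^\kappa$ consist of these lengths, the side and the parity of each cell, and the order of the roots along the trunk on each side. This order is determined by the parities, the nesting of the pockets and the order of sibling pockets. Let $\widehat S_k$ be the $k$-th rooted cell, rescaled to unit length, and $\widehat A_k$ its area. By (Q3) and induction on the depth,
\begin{equation}\label{eq:iid}
\text{the $\widehat S_k$ are independent rooted unit disks, independent of $\mathcal G^\kappa$.}
\end{equation}

\emph{Step 2: cells with a large area have a bounded rank.} By (Q1), the total area $\sum_k\ell_k^2\widehat A_k$ is tight as $\kappa\uparrow4$. By \eqref{eq:iid}, so are $\ell_1$ and the number of cells with $\ell_k\ge\eps$, for every $\eps>0$. Also by (Q1), the scale parameter in (Q2) has a positive and finite limit. With $p=4/\kappa\ge1$ and $s\ge2$, we get
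\[
s\,\Pb(\widehat A\ge s)\le Cs^{1-p}\le\frac C{\log s}\int_1^s r^{-p}\,\mathrm dr\le\frac{C'}{\log s}\,\Eb[\widehat A\wedge s].
\]
Hence, for $\delta\le1$ and $2\eps^2\le\delta$,
\[
\Pb\big(\exists k:\ \ell_k\le\eps,\ \ell_k^2\widehat A_k\ge\delta\ \big|\ \mathcal G^\kappa\big)\le\frac{C'}{\delta\log(\delta/\eps^2)}\sum_k\Eb\big[(\ell_k^2\widehat A_k)\wedge\delta\ \big|\ \mathcal G^\kappa\big].
\]
The last sum is tight by \eqref{eq:tight}. So the ranks of the cells with area at least $\delta$ are tight.

\emph{Step 3: the limit.} Embed the disks in $\D$ with fixed root and target. The curves are independent of the field. For a rational point $w\in\D$, let $E^\kappa(w)$ be the cell containing $w$. Apply Lemma \ref{l:conv} successively in the uniformizing coordinates of the pockets. We find that the rooted cells $E^\kappa(w)$, with their sides, parities and order, converge jointly in law to those at $\kappa=4$. Distinct limiting cells come from distinct cells. The area of $E^\kappa(w)$ is bounded below in probability, so its rank $k(w)$ is tight by Step 2.

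By Skorokhod's theorem, we may assume that along a subsequence all of the following converge almost surely: the field and its measures, the cells $E^\kappa(w)$, the ranks $k(w)$, the variables in $\mathcal G^\kappa$, and the $\widehat S_k$ in the embeddings of (Q1). Denote the limits by $\mathcal G$, $\ell_k$ and $\widehat S_k$. By \eqref{eq:iid}, the limits $\widehat S_k$ are independent rooted critical unit disks, independent of $\mathcal G$.

Fix $w$ and let $k=k(w)$. The area of $E^\kappa(w)$ stays bounded below, so $\ell_k>0$. We have two embeddings in $\D$ of this rooted cell: one by its Riemann map normalized at $w$, and one as $\widehat S_k$ rescaled by $\ell_k$. They differ by a M\"obius map which fixes the root. These M\"obius maps cannot degenerate. Otherwise a fixed compact set of the first embedding, whose area is bounded below, would shrink to a boundary point of the second, where the limiting measure has no mass. The fields converge in both embeddings. It follows that the rooted cell $E(w)$ at $\kappa=4$ is $\widehat S_k$ rescaled by $\ell_k$. In particular its boundary length is $\ell_k$.

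Every $k$ with $\ell_k>0$ arises in this way, because the cells $E(w)$ already carry the whole limiting area. So $\mathcal G$ is the list of the jumps of $L$ and of $R$, with their signs and their order. By \eqref{eq:LR}, this list determines $(L,R)$. Indeed, time is recovered by counting small jumps, and positions by summing the jumps larger than $\eps$ in absolute value and letting $\eps\to0$. Conversely, $(L,R)$ determines the list, since the jumps have distinct absolute values. This proves the proposition. \qed

\section{The cell system}\label{s:cells}

\subsection{Construction}

By Proposition \ref{p:branching}, we can explore each cell in turn, starting from its root. We only have to choose the targets. To this end we attach to each cell $E$ a boundary arc $I(E)$, and declare some cells to be \emph{fresh}.
\begin{itemize}
\item The initial cell $\D$ is fresh. For a fresh cell, $I(E)$ is the whole boundary, cut at the root.
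\item If the boundary of a child of $E$ shares an arc with $I(E)$, this arc is attached to the child. Otherwise the child is fresh.
\item The target of $E$ is the midpoint of $I(E)$ for quantum length.
\end{itemize}
A fresh cell has \emph{order} $n$ if it has $n$ fresh strict ancestors.

Let $(L^E,R^E)$ be the boundary length process of the cell $E$. We index the cells by the Ulam tree, ranking siblings by their lengths, and set $\Z=(L^E,R^E)_E$. The targets are read from the processes of the ancestors. Thus the law of $\Z$ is determined by \eqref{eq:LR} and Proposition \ref{p:branching}. By induction, given the processes of all their strict ancestors, the cells of a given generation are independent decorated rooted disks. The same is true for the fresh cells of a given order.

\begin{Lem}\label{l:fresh}
The fresh cells of order $n$ are the components of $A_{2n}$.
\end{Lem}

\begin{proof}
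It suffices to treat $n=1$. Stop the exploration at the fresh cells of order $1$. The arcs $I(E)$ are at least halved at each generation, so the targets are dense in $\partial\D$. By target invariance and (L1), the trunks lie in $A_1$, and each arc of $A_1$ is traced after finitely many generations.

The loops that are discovered are therefore the $\CLE_4$ loops which touch $A_1$. By (L2), these are the components of $A_2$ with value $\pm2\lambda$. Every arc of $A_2\setminus A_1$ borders one of them. So all the skeletons lie in $A_2$, and each fresh cell of order $1$ is a component of $A_2$.

Conversely, let $E$ be a component of $A_2$ with value $0$. In each component of $A_1$, the two possible values play symmetric roles. Hence $\overline E$, like a $\CLE_4$ loop, avoids $\partial\D$, and it meets only finitely many arcs of $A_1$. Every loop adjacent to $E$ touches one of these arcs. So $\partial E$ is entirely drawn after finitely many generations. Then $E$ is a cell, and it is fresh because it does not touch $\partial\D$.
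\end{proof}

In particular, the loop cells of all generations are exactly the loops of the nested $\CLE_4$.

\subsection{The sum of the squared diameters}

\begin{Prop}\label{p:square}
There is a universal constant $C$ such that, for every conformal map $f$ on $\Hb$,
\[
\Eb\sum_O\big(\diam f(O)\big)^2\le C\,\Leb(f(\Hb)),
\]
where the sum is over the components $O$ of $A$ in $\Hb$.
\end{Prop}

\begin{proof}
By symmetry we only consider components with value $-\lambda$, which we call negative. A set \emph{crosses} a half-annulus centred on $\R$ if it meets both the inner half-disc and the exterior of the outer one.

\emph{Step 1: chaining.} For a dyadic interval $I\subset\R$, let $W_I=I\times[|I|,2|I|]$ and $\widehat I=I\times[0,2|I|]$. Let $O$ be a component with $2^{m-1}<\diam O\le2^m$. Since $O$ touches $\R$, it lies below height $2^m$. The vertical segment from a point of $O$ up to height $2^m$ is covered by squares $W_I$, at most one for each size $|I|\le2^{m-1}$, and each of them has $\widehat I\cap O\ne\emptyset$. The squares of size $2^{m-1}$ obtained in this way are adjacent, and there are at most three of them. So for every continuous function $F$ on $\Hb$,
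\[
\osc_OF\le C\sum_{j\le m-1}\ \max\big\{\osc_{W_I}F:\ |I|=2^j,\ \widehat I\cap O\ne\emptyset\big\}.
\]
Let $N_I(k)$ be the number of negative components which meet $\widehat I$ and have diameter at least $2^k|I|$. The Cauchy--Schwarz inequality with weights $(m-j)^2$ gives
\begin{align}
\sum_O(\osc_OF)^2&\le C\sum_I(\osc_{W_I}F)^2\sum_{k\ge0}(k+1)N_I(k),\label{eq:sum}\\
\sup_O(\osc_OF)^2&\le C\sum_I(\osc_{W_I}F)^2\sum_{k\ge0}(k+1)\mathbf 1_{\{N_I(k)\ge1\}}.\label{eq:max}
\end{align}

\emph{Step 2: one crossing in $\Hb$.} Allow any piecewise constant boundary values in $\{0,\lambda\}$. In each dyadic half-annulus, the Poisson process of (L3) contains, with a fixed positive probability, an excursion which stays in it and joins its two real sides. These events are independent, and a negative component cannot cross such an excursion. So there is $\beta>0$ such that
\begin{equation}\label{eq:onecross}
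\Pb(\text{a negative component crosses a given half-annulus of ratio }M)\le CM^{-\beta}.
\end{equation}
In particular, components are bounded. Combining this with \eqref{eq:max}, we get
\begin{equation}\label{eq:maximal}
\Eb\sup_O(\osc_OF)^2\le C\sum_I(\osc_{W_I}F)^2.
\end{equation}

\emph{Step 3: one crossing in a family of pockets.} Let $H_M=\{w\in\Hb:1<|w|<M\}$. Call a pocket positive if its inner value is $0$ and its outer value is $\lambda$. We claim that, for $M$ larger than a universal $M_0$ and any family of disjoint positive pockets $U\subset\Hb$, the probability that one of them contains a negative component crossing $H_M$ is at most $1/2$.

Let $f_U:\Hb\to U$ be conformal and $g=\log f_U$, which maps into a horizontal strip of width $\pi$. Let $F$ be $\Re g$, truncated below at $0$ and above at $\log M$. By Koebe's theorem, $(\diam g(W_I))^2\le C\Leb(g(W_I))$ and $\diam g(W_I)\le C$. Hence
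\[
\sum_I(\osc_{W_I}F)^2\le C\,\Leb\big(\log U\cap\{-C\le\Re w\le\log M+C\}\big).
\]
A component which crosses $H_M$ gives $F$ an oscillation of $\log M$. Apply \eqref{eq:maximal} and Markov's inequality, and sum over the disjoint domains $U$. The probability in question is at most $C(\log M+C)/(\log M)^2$, which proves the claim.

\emph{Step 4: the number of crossings.} Return to zero boundary values. Let $N$ be the number of negative components crossing $H_M$, with $M\ge M_0$. We reveal them one at a time.

Start the construction of $A$ with the level line from $s$ to $2s$. With probability tending to $1$ as $s\to\infty$, it avoids $\{|w|\le M\}$, and then only one pocket matters. If this pocket is not positive, split it. This reveals one negative component and leaves only positive pockets.

Now repeat the following round, always discarding the pockets which do not cross $H_M$. Take a positive pocket, and run its level line until it first closes a pocket which crosses $H_M$, or until its end if there is none. The part not yet explored is again a positive pocket. Split the pocket that was closed, which reveals one negative component and leaves positive pockets.

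By (L1) the procedure ends after finitely many rounds, and it finds every negative component crossing $H_M$. Each round finds at most one, and only positive pockets remain at the end of a round. By Step 3 and the Markov property, letting $s\to\infty$, we get $\Pb(N\ge k+1)\le\frac12\Pb(N\ge k)$ for $k\ge1$. With \eqref{eq:onecross}, this gives $\Eb N\le CM^{-\beta}$.

\emph{Step 5: conclusion.} For $k$ larger than some constant $k_0$, Step 4 yields $\Eb N_I(k)\le C2^{-\beta k}$. A component which meets $\widehat I$, and has diameter between $|I|$ and $2^{k_0+1}|I|$, touches $\R$ within distance $C|I|$ of $I$. It therefore crosses one of a bounded number of fixed half-annuli of ratio $M_0$. So the bound holds for all $k\ge0$. Take $F=f$ in \eqref{eq:sum}, and use $(\diam f(W_I))^2\le C\Leb(f(W_I))$.
\end{proof}

\begin{Lem}\label{l:shrink}
Almost surely, the largest diameter of a cell of generation $n$ tends to $0$.
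\end{Lem}

\begin{proof}
Let $P_k(w)$ be the component of $A_k$ containing $w$. Apply Proposition \ref{p:square} in each component of $A_k$. The sum of the fourth powers of the diameters of the components of $A_{k+1}$ has expectation at most $C\int_\D\Eb[(\diam P_k(w))^2]\,\mathrm dw$, which tends to $0$ by (L2). So the fresh cells of order $n$ shrink uniformly as $n\to\infty$.

Each cell has finitely many children of diameter larger than $\eps$. By K\"onig's lemma, it remains to consider an infinite line of descent $(E_n)$ which is eventually never fresh. We may assume that its only fresh cell is $\D$. Let $K=\bigcap_n\overline{E_n}$, which is compact and connected. It contains no arc of $\partial\D$, since the length of $I(E_n)$ tends to $0$.

By Lemma \ref{l:fresh}, each component of $A_2$ is disjoint from $E_n$ for large $n$. So $K$ avoids these components, and also the arcs of $A_2\setminus A_1$, each of which lies between two of them. If $K$ were not a point, it would then contain a piece of an arc of $A_1$, and hence a piece of a trunk. This is impossible, since the closures of the cells of later generations contain no such piece.
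\end{proof}

\section{The Brownian excursion of the cell system}\label{s:brownian}

\subsection{Spinal decomposition under $\gamma_z$}

We now find the same cell system inside a Brownian excursion. For an excursion $e$ above level $a$ and $b\le a$, let $x_b^-(e)$ and $x_b^+(e)$ be the abscissae of the start and of the end of the excursion above $b$ which contains $e$. Fix $v\in(0,z)$. We say that $e$ is on the \emph{spine} if $x_b^-(e)<v<x_b^+(e)$ for all $b\le a$. At a splitting, at most one sibling keeps this property. So there is at most one such $e$ at each level. Let $\zeta$ be the supremum of the levels where there is one, and set
\[
L_b=v-x_b^-,\qquad R_b=x_b^+-v,\qquad b<\zeta.
\]
At a jump of $L$, a sub-excursion of size $-\Delta L$ branches off before the spine. At a jump of $R$, a sub-excursion of size $-\Delta R$ branches off after it. We call them the \emph{children} of $u$. A child is reversed exactly when the jump is positive.

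\begin{Prop}\label{p:spine}
Under $\gamma_z$, the process $(L,R)$ satisfies \eqref{eq:LR}. Conditionally on it, the children are independent, and a child of size $r$ has law $\gamma_r$. The excursions on the spine shrink to a single time as $b\uparrow\zeta$.
\end{Prop}

\begin{proof}
We follow the computation of \cite[Section 3.2]{ADS}. Recall from there that It\^o's measure of excursions in $\Hb$ is $\n_+=\int\gamma_r\,\mathrm dr/(2\pi r^2)$. Weight $\n_+$ by the counting measure on the excursions $e$ above $a$. By Bismut's description, $e$ then has ``law'' $\n_+$. The path after $e$ and the time reversal of the path before $e$ are independent Brownian motions, run until they have descended by $a$.

The excursions of each of these Brownian motions above its running minimum form a Poisson process of intensity $2\n_+$. Read downwards from level $a$, the processes $x^\pm(e)$ are thus independent Cauchy processes with L\'evy measure $\mathrm dr/(\pi r^2)$. Given them, the excursions which branch off are independent, with the laws $\gamma_r$ given by their sizes. The symmetric Cauchy process is reversible for Lebesgue measure. Reversing time and disintegrating over the size of $u$, we obtain
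\begin{equation}\label{eq:many}
\gamma_z\Big[\sum_eH\big((x^-_b(e),x_b^+(e))_{b\le a}\big)\Big]=\Eb\Big[H\big((\xi_b^-,\xi_b^+)_{b\le a}\big)\frac{z^2}{(\xi^+_a-\xi_a^-)^2}\Big],
\end{equation}
where $\xi^-,\xi^+$ are independent Cauchy processes started from $0$ and $z$. The conditional law of the excursions which branch off is unchanged. This holds for almost every $z$. By scaling, it holds for every $z$ and almost every $a$, which is enough. Inserting the indicator that $e$ is on the spine gives the first two assertions.

Points are polar for the Cauchy process. By \eqref{eq:many}, almost surely no $x_b^\pm(e)$ or $x_{b-}^\pm(e)$ is equal to $v$. Suppose that the spine did not shrink to a single time. Its limit would be a path above level $\zeta$ which starts strictly to the left of $v$ and ends strictly to its right. If this path splits at level $\zeta$, one of the two parts has the same property. By right-continuity the spine would continue above $\zeta$, a contradiction.
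\end{proof}

Let $t_*$ be the time to which the spine shrinks. A time $t$ which is not in a child is such that $y(t)$ is the minimum of $y$ between $t$ and $t_*$. These times form a set of zero Lebesgue measure.

We iterate this decomposition in each child, after changing $x$ to $-x$ if its size is negative. We choose $v$ by the rule of Section \ref{s:cells}, which only involves the processes of the ancestors. This attaches to $u$ a family $\Z(u)$ of processes indexed by the Ulam tree. By Propositions \ref{p:branching} and \ref{p:spine},
\begin{equation}\label{eq:samelaw}
\Z(u)\text{ under }\gamma_z\text{ has the same law as }\Z.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main} (i) and (iii)}

\emph{Construction of $u$.} Given the earlier generations, the areas of the cells of generation $n$ and the durations of the sub-excursions of generation $n$ have the same joint law, by our normalization of $\mu$. The largest area tends to $0$ by Lemma \ref{l:shrink}. So the largest duration also tends to $0$, and the endpoints of the sub-excursions of all generations form a dense set of times.

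The family $\Z(u)$ gives the order of these times and the position of $u$ at each of them. It thus determines $u$ up to reparametrization. The parametrization is recovered from the quadratic variation of $y$, computed by counting successive displacements of size $\eps$. Hence $u=\Psi(\Z(u))$ almost surely, for a measurable map $\Psi$. We \emph{define}
\[
u=\Psi(\Z),
\]
which is a function of $\mathcal S$. By \eqref{eq:samelaw}, it has law $\gamma_z$ and $\Z(u)=\Z$. This proves (i). From now on each cell $E$ is identified with a sub-excursion, whose duration we denote by $T_E$.

\emph{Duration is area.} The skeletons lie in $\bigcup_kA_k$, so they carry no $\mu$-mass. Thus $\mu(\D)=\sum_E\mu(E)$ and $T(u)=\sum_ET_E$, where the sums are over generation $n$. Given the $\sigma$-field $\mathcal G_n$ of the processes of earlier generations, the pairs $(\mu(E),T_E)$ are independent, and $\mu(E)$ and $T_E$ have the same law. Fix $\delta\le1$. With probability tending to $1$ as $n\to\infty$,
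\[
\mu(\D)-T(u)=\sum_E\big(\mu(E)\mathbf 1_{\{\mu(E)\le\delta\}}-T_E\mathbf 1_{\{T_E\le\delta\}}\big).
\]
Given $\mathcal G_n$, the right-hand side is centred, with variance at most $4\delta\sum_E\Eb[\mu(E)\mathbf 1_{\{\mu(E)\le\delta\}}\,|\,\mathcal G_n]$. By \eqref{eq:tight}, this last sum is tight uniformly in $n$ and $\delta$. Letting $\delta\to0$ gives $\mu(\D)=T(u)$. The same argument gives $\mu(E)=T_E$ for every cell.

\emph{The curve.} Let $\p_0$ be constant, equal to the root. Suppose that $\p_n$ is continuous, and equal to the root of $E$ on the time interval of each cell $E$ of generation $n$. For $t$ in this interval, let $a$ be the height at which $t$ leaves the spine of $E$, measured from the base of $E$. This is a continuous function of $t$. Set $\p_{n+1}(t)=\eta_E(a)$, where $\eta_E$ is the trunk of $E$, and $\p_{n+1}=\p_n$ at other times. Then $\p_{n+1}$ has the same properties at generation $n+1$.

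By Lemma \ref{l:shrink}, $\p_n$ converges uniformly to a continuous curve $\p$, which maps the time interval of $E$ into $\overline E$. Since $T_E=\mu(E)$ for all cells, $\p$ sends Lebesgue measure on this interval to $\mu|_E$. So it maps the interval onto $\overline E$.

Every sub-excursion and every splitting lies on the spine of some cell, because durations tend to $0$. In particular, $\p$ takes the same value at both ends of a sub-excursion. Reversed sub-excursions correspond to the positive jumps of $\Z$, that is, to the loops of the nested $\CLE_4$. Those which precede their sibling are jumps of some $L^E$, that is, loops to the left of a trunk, where $h$ jumps by $-2\lambda$. This proves (iii). \qed

\section{Reconstruction of the surface}\label{s:reconstruction}

We embed the disk so that the points at clockwise lengths $0$, $z/3$ and $2z/3$ from the root are the cube roots of unity. Call $\mathcal M$ this set of three points. By conformal invariance, $h$ is still a GFF independent of $\phi$.

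\subsection{Two surfaces with the same excursion}

\begin{Lem}\label{l:homeo}
Consider two coupled copies of $(\phi,h)$ with the same excursion $u$. Almost surely, there is a homeomorphism $F$ of $\overline\D$ which fixes $\mathcal M$ pointwise, maps each cell to its counterpart, and satisfies $F\circ\p=\p'$.

Suppose moreover that the fresh cells of order $n$ are the same in both copies, as rooted surfaces decorated by $h$, except possibly for one cell $E$. Then $F$ is conformal on $\D\setminus\overline E$. If there is no exception, $F$ is the identity.
\end{Lem}

\begin{proof}
The two copies have the same $\Z$. By Lemma \ref{l:glue} and induction, there are compatible homeomorphisms between the skeletons of the first $k$ generations. Extend the $k$-th one inside each remaining cell by any homeomorphism of Jordan domains. Finitely many of these cells have diameter larger than $\eps$, so we get a homeomorphism $F_k$ of $\overline\D$. By Lemma \ref{l:shrink} in both copies, $F_k$ and $F_k^{-1}$ converge uniformly. The limit $F$ has the first properties.

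If a fresh cell is the same in both copies, the conformal isomorphism between the two versions preserves roots, level lines and lengths. So it agrees with $F$ on the skeletons inside this cell, which are dense. By Lemma \ref{l:fresh}, $F$ is therefore conformal on $(\D\setminus\overline E)\setminus A_{2n}$.

By (L1), each point of $A_k\setminus A_{k-1}$ has a neighbourhood which meets only one arc of $A_k$. By (L4), we may then remove $A_{2n},A_{2n-1},\dots,A_1$ in turn, and $F$ is conformal on $\D\setminus\overline E$. If there is no exceptional cell, $F$ is a M\"obius map with three fixed points.
\end{proof}

\begin{Lem}\label{l:distortion}
Let $F$ be a homeomorphism of $\overline\D$ which fixes $\mathcal M$ pointwise and is conformal off a compact set $K$ of diameter $\delta$. Then for $w\in\overline\D$ and $d=\dist(K,\mathcal M\cup\{w\})$,
\[
|F(w)-w|\le C\delta\min(1,\delta/d).
\]
\end{Lem}

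\begin{proof}
We may assume that $\delta$ is small. Let $G$ be a homeomorphism of the plane which is conformal off a disc $B(w_0,\delta)$, with $G(w)=w+o(1)$ at infinity. The area theorem gives $|G(w)-w|\le C\delta^2/|w-w_0|$ outside $B(w_0,2\delta)$. Since $G$ is a homeomorphism, it follows that $|G(w)-w|\le C\delta$ inside this disc.

Extend $F$ to the sphere by reflection. It is conformal off $K$ and its mirror image $K^*$. Rotate the sphere so that $\infty$ is far from both. Then $K\cup K^*$ is covered either by one disc of radius $O(\delta)$, or by two such discs which are far apart compared with their radii.

In the second case, pull back the complex structure by $F$ on the first disc only, and uniformize. This gives a map $G_1$ as above, such that $F\circ G_1^{-1}$ is conformal off the image of the second disc. That image has diameter $O(\delta)$. In both cases we can thus write $F=m\circ G_2\circ G_1$, where $m$ is a M\"obius map and $G_1,G_2$ are as above.

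The map $G_2\circ G_1$ moves $w$ and the points of $\mathcal M$ by at most $C\delta\min(1,\delta/d)$ in the spherical metric. Since $F$ fixes $\mathcal M$, the map $m$ is within a constant times this distance of the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (ii)}

Let $U$ be uniform on $[0,1]$ and independent of everything else, and set $Y=\p(U\,T(u))$. We first show that $Y$ is a function of $(u,U)$.

Fix $n$. Let $E_1,E_2,\dots$ be the fresh cells of order $n$, and let $S_j$ be the decorated rooted surface carried by $E_j$. Given the processes of their strict ancestors, the $S_j$ are independent. The rest of $\Z$ consists of one function of each $S_j$. So the $S_j$ are still independent given $(u,U)$.

By the last assertion of Lemma \ref{l:homeo}, two copies which are conditionally independent given $(u,U,(S_j)_j)$ have the same $Y$. Hence $Y$ is a function of these variables. Let $Y^{(j)}$ be its value after $S_j$ has been resampled conditionally on $u$. By Lemma \ref{l:homeo}, $Y^{(j)}=F(Y)$ for a homeomorphism $F$ which is conformal off $\overline{E_j}$. Let $\delta_j=\diam E_j$ and $d_j=\dist(E_j,\mathcal M\cup\{Y\})$. The Efron--Stein inequality and Lemma \ref{l:distortion} give
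\[
\Eb\big[\operatorname{Var}(Y\,|\,u,U)\big]\le\frac12\sum_j\Eb|Y-Y^{(j)}|^2\le C\,\Eb\sum_j\delta_j^2\min(1,\delta_j/d_j)^2.
\]

By (iii), the conditional law of $Y$ given $(\phi,h)$ is $\mu/\mu(\D)$. So $Y$ is independent of $h$. Each $E_j$ is a component of $A_{2n}$, contained in a component $P$ of $A_{2n-1}$, and
\[
\min(1,\delta_j/d_j)^2\le\theta(P):=\min\Big(1,\frac{\diam P}{\dist(P,\mathcal M\cup\{Y\})}\Big)^2.
\]
We apply Proposition \ref{p:square} in each $P$, conditionally on $A_{2n-1}$ and $Y$. This yields
\[
\Eb\big[\operatorname{Var}(Y\,|\,u,U)\big]\le C\,\Eb\sum_P\theta(P)\Leb(P)=C\int_\D\Eb\big[\theta(P_{2n-1}(w))\big]\,\mathrm dw.
\]
The right-hand side tends to $0$ as $n\to\infty$, by (L2) and dominated convergence. The left-hand side does not depend on $n$, so it vanishes.

As $\p$ is continuous, it is therefore a function of $u$. So are the measure $\mu$, which is the image of Lebesgue measure, and all the cells, which are the images of their time intervals. The same holds for $\nu$, because the roots of the cells on $\partial\D$ are dense and their length coordinates are read from $\Z$. The boundary value of $h$ on each cell is also read from $\Z$. By Lemma \ref{l:fresh}, $\Eb[h\,|\,A_{2n}]$ is then a function of $u$, and so is $h$ by (L2).

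It remains to recover $\phi$. Take two copies with the same $u$, and hence the same $\mu$ and $\nu$. Mark in both the same second boundary point, sampled from $\nu$, and embed them in the strip as in Section \ref{s:disks}. The two area measures then differ by a horizontal translation.

Apply an independent Gaussian horizontal translation to the field in the strip, and add an independent Gaussian constant. On any ball which avoids the vertical line where the conditioned Brownian motion starts, the resulting law is absolutely continuous with respect to that of a fixed log-correlated Gaussian field. By (Q4), a fixed measurable map therefore recovers the field from the area measure on such a ball, for almost every translation and constant. Apply this map to the two copies, with translations chosen so that their measures match. The two fields coincide off two vertical lines, and hence everywhere. Thus $\mathcal S$ is a measurable function of $u$. \qed

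\end{document}
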